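# The classification of affine processes on arbitrary closed state spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which closed subsets of $\mathbb R^d$ carry an affine diffusion or jump-diffusion, and with which coefficients. No convexity, smoothness or nondegeneracy is assumed. In suitable affine coordinates, the covariance has a normal form built from a Euclidean Jordan algebra and one of its representations. The state space is a union of explicit leaves, and the drift obeys a first-order inequality with explicit constants. For every closed convex state space we obtain complete admissibility conditions and, when the large jumps have finite mean, well-posedness and the transform formula. In each dimension only finitely many sets, up to affine equivalence, carry a nondegenerate affine diffusion, and we list them. A proper cone occurs if and only if it is symmetric.

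## 1. Introduction

Let $V$ be a finite-dimensional normed real vector space, and let $D\subset V$ be closed with affine hull $V$. An **affine triplet** $(b,C,\nu)$ on $D$ consists of:

- an affine map $b:V\to V$;
- an affine family $C(p)$ of symmetric bilinear forms on $V^*$, with $C(p)\succeq0$ for $p\in D$;
- Lévy measures $\nu(p,dj)$, $p\in D$, depending affinely on $p$.

With $\chi(j)=j1_{|j|\le1}$, its generator is
$$
\mathcal Gf=\tfrac12\operatorname{Tr}(C\nabla^2f)+df(b)+\int\big(f(\cdot+j)-f-df(\chi(j))\big)\,\nu(\cdot,dj).
$$
The triplet is **admissible** if $\mathcal Gf(p)\ge0$ whenever $f\in C_c^\infty(V)$ is nonnegative on $D$ and vanishes at $p\in D$. This is clearly necessary for the existence of a $D$-valued process from every starting point. It is sufficient when the large jumps have finite mean (Theorem C), and in particular for diffusions.

Every affine Markov process, in the sense of an exponential-affine Fourier–Laplace transform, has an affine triplet [7, 16]. Duffie, Filipović and Schachermayer [8] found the admissible triplets on $\mathbb R_+^m\times\mathbb R^n$. They also observed, in their Section 12, that other state spaces occur. This raised the problem of finding all of them.

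**Previous results.** Complete admissibility conditions are known for positive semidefinite matrices (Cuchiero, Filipović, Mayerhofer and Teichmann [5]) and for irreducible symmetric cones (Cuchiero, Keller-Ressel, Mayerhofer and Teichmann [6]). On general proper cones, [6] gives necessary conditions, which are sufficient when $C=0$. It also gives examples of diffusions on nonsymmetric cones. Diffusions have been classified in dimension two (Gourieroux and Sufana [11]) and on polyhedral and quadratic state spaces (Spreij and Veerman [20]). Low-rank Wishart processes are characterized in [12]. Even homogeneous cones were not understood; see [17].

Abi Jaber, Bouchard and Illand [1] gave a first-order invariance criterion for arbitrary closed sets, with the aim of constructing affine and polynomial diffusions on them. It was extended to jumps in [2] and to Hilbert spaces in [3]. The criterion tests a given set and given coefficients, but does not say which ones pass.

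**What is new.** We derive the geometry of $D$ instead of prescribing it. The main step is to show that, on the span of the affine functions nonnegative on $D$, the covariance defines a Jordan product of a very restricted kind.

The algebraic argument in Section 4 uses the Koecher–Vinberg characteristic function. It adapts ideas from the study of infinitesimal automorphisms of Siegel domains by Kaup, Matsushima and Ochiai [15]. Closely related nonsemisimple Jordan algebras occur in work of Dorfmeister and of Rothaus [19]. We prove what we need directly, using only standard facts about cones and Jordan algebras [10, 13].

## 2. Results

### The normal form

A **Jordan system** consists of the following data. Any of the spaces may be zero.

1. A Euclidean Jordan algebra $J$, with unit $e$, inner product $\langle x,a\rangle=\operatorname{tr}(xa)$ and cone of squares $J_+$. Its simple ideals $J_i$ have units $e_i$, ranks $r_i$ and Peirce constants $d_i$. We put $d_i=0$ if $r_i=1$.
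2. A Euclidean space $M$ and a linear map $\rho:J\to\operatorname{Sym}(M)$ with $\rho(e)=I$ and $\rho(a^2)=\rho(a)^2$. Define $Q:M\times M\to J$ by $\langle Q(y,m),a\rangle=\langle\rho(a)y,m\rangle$.
3. A Euclidean space $Z$ and an affine map $S:Z\to\operatorname{Sym}(M)$ whose values commute with $\rho(J)$, with $S(z_0)=I$ for some $z_0$.
4. A Euclidean space $H$ and an affine map $N:J\oplus M\oplus Z\to\operatorname{Sym}(H)$.
5. Derivations $\delta_h$ of $J$ and skew operators $K_h$ on $M$, linear in $h\in H$, with $[K_h,\rho(a)]=\rho(\delta_ha)$ and $[K_h,S(z)]=0$.

On $J\oplus M\oplus Z\oplus H$, write points as $p=(x,y,z,\lambda)$ and covectors as $u=(a,m,\zeta,h)$. The **normal form** is
$$
\begin{aligned}
C(p)(u,u)={}&4\langle x,a^2\rangle+4\langle y,\rho(a)m\rangle+\langle S(z)m,m\rangle\\
&+2\langle\delta_hx,a\rangle+2\langle K_hy,m\rangle+\langle N(x,y,z)h,h\rangle .
\end{aligned}\tag{2.1}
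$$
The basic example has $y$ a Brownian matrix and $x-yy^\top$ an independent Wishart process. The coordinates $z$ have no diffusion. The coordinates $\lambda$ cover stochastic integrals such as a Heston log-price or a Lévy area.

Let $S^+$ denote the pseudoinverse. We show in Section 5.1 that $C(p)\succeq0$ implies
$$
S(z)\succeq0,\qquad y\in\operatorname{ran}S(z),\qquad w:=x-Q(y,S(z)^+y)\in J_+ .\tag{2.2}
$$
Let $k=(k_i)$ list the ranks of the components of $w$ in the ideals $J_i$. Let $J_+^k$ be the set of elements of $J_+$ with these ranks, and put
$$
O(z,k)=\{(w_1+Q(y_1,S(z)^+y_1),\,y_1,\,z):\ w_1\in J_+^k,\ y_1\in\operatorname{ran}S(z)\}.
$$
Let $H(z,k)$ be the span of the ranges of $N$ on $O(z,k)$. The **leaf** through $p$ is $O(z,k)\times(\lambda+H(z,k))$. The **critical drift** at $p$ is
$$
\gamma(p)=\sum_i\Big(d_ik_i+\frac{\operatorname{rank}(\rho(e_i)S(z))}{r_i}\Big)e_i\in J .
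$$
A covector $u$ is a **normal** at $p\in D$ if, for some $c\ge0$, we have $u(q-p)\ge-c|q-p|^2$ for all $q\in D$.

**Theorem A (arbitrary closed sets).** *An affine triplet on $D$ is admissible if and only if there are a Jordan system and an affine identification $V\cong J\oplus M\oplus Z\oplus H$ such that:*

- **(A1)** *$C$ has the normal form (2.1).*
- **(A2)** *$D$ is a union of leaves.*
- **(A3)** *For every $p\in D$, the measure $\nu(p,\cdot)$ is carried by $D-p$, and every normal $u$ at $p$ satisfies*
$$u\big(b(p)-\gamma(p)\big)\ge\int u(\chi(j))\,\nu(p,dj).$$

The support condition makes this integral well defined in $(-\infty,\infty]$. For general $D$ a condition of type (A3) is unavoidable. For example, when $C=0$ and $\nu=0$, it is Nagumo's condition for the equation $\dot p=b(p)$.

For convex sets, the normals can also be listed. For $\eta\in M$ put
$$
W_\eta(p)=x-2Q(y,\eta)+Q(S(z)\eta,\eta),\qquad
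\gamma_i=d_i(r_i-1)+\frac{\dim\rho(e_i)M}{r_i}.
$$
We write $u'$ for the linear part of an affine map $u$.

**Theorem B (convex sets).** *Let $D$ be convex. An affine triplet on $D$ is admissible if and only if, in suitable affine coordinates, $C$ has the form (2.1) and the following hold.*

- **(B1)** *For some closed convex set $F\subset Z$ containing $z_0$, on which $S\succeq0$,*
$$D=\{p:\ z\in F,\ W_\eta(p)\in J_+\text{ for all }\eta\in M\}.$$
- **(B2)** *Each $\nu(p,\cdot)$ is carried by the recession cone of $D$.*
- **(B3)** *At every zero $p\in D$ of $u$,*
$$u'(b(p))\ge\gamma_u+\int u'(\chi(j))\,\nu(p,dj),$$
 *for the following two families of affine functions $u$:*
  - *affine functions of $z$ that are nonnegative on $F$, with $\gamma_u=0$;*
  - *$u=\langle c,W_\eta\rangle$, where $c\in J_i$ is a primitive idempotent and $\eta\in M$, with $\gamma_u=\gamma_i$.*

*In particular, whenever (2.1) is positive semidefinite on a set (B1), the triplet $(\sum_i\gamma_ie_i,C,0)$ is admissible.*

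Let $A$ be the space of real affine functions on $V$. Let $P\subset A$ be the cone of those that are nonnegative on $D$, and let $P^\circ$ be its relative interior.

**Theorem C (the processes).** *Suppose the triplet is admissible and $\int_{|j|>1}|j|\,\nu(p,dj)<\infty$ on $D$. For every initial law, the martingale problem for $\mathcal G$ has a càdlàg $D$-valued solution.*

*If $D$ is convex or $\nu=0$, the solution is unique in law and Markov. In these cases, for every $\psi_0\in P^\circ+iA$, the Riccati equation $\dot\psi=-e^{\psi}\mathcal Ge^{-\psi}$ has a global solution in $P^\circ+iA$, and*
$$\mathbb E_p\,e^{-\psi_0(X_t)}=e^{-\psi_t(p)}.$$

Transform formulas on convex sets were previously obtained in [21], with well-posedness as an assumption.

### Consequences

**Corollary 1 (nondegenerate state spaces).** *A closed set carries an admissible triplet with $C$ positive definite at some point of the set if and only if it is affinely equivalent to*
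$$\{(x,y)\in J\oplus M:\ x-Q(y,y)\in J_+\}\times\mathbb R^n.\tag{2.3}$$
*These sets are exactly the finite products of:*

1. *the line $\mathbb R$;*
2. *the sets $\{(x,y)\in\operatorname{Herm}_r(\mathbb F)\times\mathbb F^{r\times s}:x\succeq yy^*\}$, where $\mathbb F\in\{\mathbb R,\mathbb C,\mathbb H\}$, $r\ge1$ and $s\ge0$;*
3. *the sets $\{(t,x,y)\in\mathbb R\times\mathbb R^l\times\mathbb R^s:\ t-|y|^2\ge|x-(\langle E_iy,y\rangle)_{i\le l}|\}$, where $l\ge2$, $s\ge0$, and the $E_i$ are pairwise anticommuting symmetric matrices with $E_i^2=I$;*
4. *the 27-dimensional exceptional symmetric cone.*

*Thus such a set is automatically convex, and there are finitely many in each dimension up to affine equivalence. A proper convex cone occurs if and only if it is symmetric.*

The classification also restricts the corners of invariant sets for diffusions that are not affine.

**Corollary 2 (corners of general diffusions).** *Let $D$ be stochastically invariant for a diffusion as in [1]: the coefficients are continuous with linear growth, and the covariance extends from $D$ to a $C^{1,1}_{\rm loc}$ map $C$. Let $T$ be the contingent cone of $D$ at $p\in D$. Suppose that, for some $q\in T$, the derivative $\partial_qC(p)$ is positive definite on $\ker C(p)$. Then $T$ is linearly isomorphic to the product of a symmetric cone and a vector space.*

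## 3. Admissibility and flows

For $u\in V^*$, define the affine vector field $\xi_u(p)=C(p)(u,\cdot)$. Call $(D,C)$ **tangential** if $C\succeq0$ on $D$ and the flows of all the $\xi_u$ preserve $D$.

At $p\in D$, choose covectors $v_l$, $1\le l\le\operatorname{rank}C(p)$, orthonormal for $C(p)$. Put
$$\theta(p,u)=\sum_lv_l\big(\xi_u'\,\xi_{v_l}(p)\big).$$
We have $C(p)=\sum_l\xi_{v_l}(p)^{\otimes2}$ and $u(\xi_v'q)=v(\xi_u'q)$. Hence every smooth $f$ satisfies
$$
\operatorname{Tr}(C\nabla^2f)(p)=\sum_l\xi_{v_l}^2f(p)-\theta(p,df(p)).\tag{3.1}
$$

The next lemma is a form of the criterion of [1, 2]. The sufficiency argument follows [1]. For necessity we give a short deterministic proof.

**Lemma 3.1.** *An affine triplet is admissible if and only if $(D,C)$ is tangential, each $\nu(p,\cdot)$ is carried by $D-p$, and every normal $u$ at every $p\in D$ satisfies*
$$u(b(p))-\tfrac12\theta(p,u)\ge\int u(\chi(j))\,\nu(p,dj).\tag{3.2}$$
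*In that case $\mathcal Gf(p)\ge0$ whenever $f\in C_c^\infty$ attains its minimum over $D$ at $p$.*

*Proof.* Assume these conditions, and let $p$ minimize $f$ on $D$. Then $df(p)$ is a normal, $\xi_{v_l}^2f(p)\ge0$, and $f(p+j)\ge f(p)$ for $\nu(p,\cdot)$-almost every $j$. So (3.1) and (3.2) give $\mathcal Gf(p)\ge0$.

Conversely, assume admissibility. Nonpositive test functions supported off $D$ give the support condition.

Let $u$ be a normal at $p$. The negative part of $u(\chi(j))$ is then $\nu(p,\cdot)$-integrable. Let $g$ be smooth near $p$ and nonnegative on $D$ near $p$, with $g(p)=0$ and $dg(p)=u$. Let $\vartheta$ be a smooth $[0,1]$-valued cutoff, supported in the unit ball and equal to $1$ near $0$. Testing with $g\,\vartheta((\cdot-p)/\varepsilon)$ gives
$$
0\le\tfrac12\operatorname{Tr}(C\nabla^2g)(p)+u(b(p))-\int(1-\vartheta(j/\varepsilon))\,u(\chi(j))\,\nu(p,dj)+o(1).
$$
By Fatou's lemma,
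$$
-\infty<\int u(\chi(j))\,\nu(p,dj)\le\tfrac12\operatorname{Tr}(C\nabla^2g)(p)+u(b(p)).\tag{3.3}
$$

Using a Euclidean norm, choose $g_0=u(\cdot-p)+c\|\cdot-p\|^2$ nonnegative on $D$. Apply (3.3) to $g_0-tg_0^2$ and let $t\to\infty$. This gives $C(p)(u,u)=0$. Thus every $\xi_v$ is annihilated by every normal, and Bony's invariance theorem [4] shows that its flow preserves $D$.

Finally, let $\Sigma=p+\bigcap_l\ker v_l$. The map $(s,q)\mapsto\exp(\sum_ls_l\xi_{v_l})q$, for $q\in\Sigma$, is a local diffeomorphism at $(0,p)$. Let $\pi$ be the second component of its inverse. Near $p$, it maps $D$ into $D$. Its differential at $p$ is a projection along $\operatorname{ran}C(p)\subset\ker u$.

Hence $g=g_0(\pi)$ is allowed in (3.3). It vanishes along each curve $\exp(s\xi_{v_l})p$ for small $s$, so (3.1) gives (3.2). ∎

## 4. The algebraic structure

Write $L_u$ for multiplication by $u$.

**Proposition 4.1.** *Let $B$ be a finite-dimensional commutative real algebra, not assumed associative or unital. Let $P\subset B$ be a closed pointed convex cone with nonempty interior $P^\circ$, and let $\mathfrak g$ be the Lie algebra of its linear automorphism group. Suppose that*
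$$u^2\in P\quad\text{and}\quad L_u\in\mathfrak g\qquad\text{for all }u\in B.$$
*Then $B$ is a Jordan algebra. Moreover $B=J\oplus M\oplus B_0$, where:*

1. *$J$ is a Euclidean Jordan subalgebra with unit $e$, and $JM\subset M$, $MM\subset B_0$, $B_0B=0$.*
2. *The map $\rho(a)=2L_a|_M$ satisfies $\rho(e)=I$ and $\rho(a^2)=\rho(a)^2$. Also $(am)m_1=m(am_1)$ for $a\in J$ and $m,m_1\in M$.*
3. *The $J$-component of every element of $P$ lies in $J_+$.*
4. *Every $T\in\mathfrak g$ with $Te=0$ and $TB_0=0$ is a derivation of $B$.*

*Proof.* **Step 1: the characteristic function.** For $x\in P^\circ$ put
$$\varphi(x)=\log\int_{P^*}\exp(-\ell(x))\,d\ell,\qquad x^*=-d\varphi(x),\qquad g_x=\nabla^2\varphi(x).$$
The functional $x^*$ is nonnegative on $P$, and $g_x$ is positive definite. For $T\in\mathfrak g$, a change of variables gives $\varphi(\exp(tT)x)=\varphi(x)-t\operatorname{Tr}T$. Differentiating in $t$, and then in $x$, yields
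$$x^*(Tx)=\operatorname{Tr}T,\qquad g_x(Tx,v)=x^*(Tv).\tag{4.1}$$
Taking $T=L_u$ gives
$$g_x(L_xu,v)=x^*(uv),\qquad\operatorname{Tr}L_u=g_x(x^2,u).\tag{4.2}$$
In particular, **$L_x$ is diagonalizable with nonnegative eigenvalues for every $x\in P^\circ$.**

If $u^2=0$, then $v^2+2tuv\in P$ for all real $t$. Since $P$ is closed and pointed,
$$u^2=0\ \Longrightarrow\ uB=0.\tag{4.3}$$

**Step 2: polynomial vector fields.** Let $\mathfrak g_n$ be the space of homogeneous polynomial vector fields $R$ of degree $n$ on $B$ whose derivative $R'(x)$ lies in $\mathfrak g$ for every $x$.

*Claim 1. If $n\ge2$, $R\in\mathfrak g_n$ and $\operatorname{div}R=0$, then $R=0$.*

Let $\widehat R$ be the symmetric multilinear map associated with $R$. By polarization, each $\widehat R(u_1,\dots,u_{n-1},\cdot)$ is a traceless element of $\mathfrak g$. The two identities (4.1) give, for $x\in P^\circ$,
$$g_x(R(x),v)=x^*\big(\widehat R(x,\dots,x,v)\big)=\operatorname{Tr}\widehat R(x,\dots,x,v,\cdot)=0.$$
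This proves Claim 1.

*Claim 2. Any two fields $R_1,R_2\in\mathfrak g_2$ commute.*

Let $U=[R_1,R_2]=R_2'R_1-R_1'R_2$. Its derivative is
$$R_2''(R_1,\cdot)-R_1''(R_2,\cdot)+[R_2',R_1'],$$
so $U\in\mathfrak g_3$. Euler's identity and (4.1) give $R\varphi=-\frac1n\operatorname{div}R$ for $R\in\mathfrak g_n$. Therefore
$$
-\tfrac13\operatorname{div}U=U\varphi=-\tfrac12\big(R_1\operatorname{div}R_2-R_2\operatorname{div}R_1\big)=-\tfrac12\operatorname{div}U.
$$
So $\operatorname{div}U=0$, and Claim 1 gives $U=0$.

**Step 3: the Jordan identity.** The field $R(x)=x^2$ lies in $\mathfrak g_2$. For $T\in\mathfrak g$, put
$$R_T(x)=2x(Tx)-T(x^2).$$
Its derivative is $2L_{Tx}+2[L_x,T]$. Hence
$$R_T\in\mathfrak g_2,\qquad\operatorname{div}R_T(x)=2\operatorname{Tr}L_{Tx}.\tag{4.4}$$
Expanding $[R,R_{L_u}]=0$, for all $u$, gives
$$L_{x^3}+2L_x^3=L_{x^2}L_x+2L_xL_{x^2},\tag{4.5}$$
where $x^3=xx^2$. Applied to $x$, this says $x^2x^2=xx^3$. Differentiating the latter identity gives
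$$4L_{x^2}L_x=L_{x^3}+L_xL_{x^2}+2L_x^3.$$
Together with (4.5), this yields $[L_x,L_{x^2}]=0$. So $B$ is a Jordan algebra.

**Step 4: the decomposition.** Choose an idempotent $e$, possibly zero, for which the $1$-eigenspace of $L_e$ has maximal dimension. Let $J,M,B_0$ be its Peirce spaces for the eigenvalues $1,\frac12,0$. By the Peirce rules [13], $J$ and $B_0$ are subalgebras, $JM\subset M$, and $MM\subset J\oplus B_0$.

A nonzero idempotent in $B_0$ could be added to $e$, contradicting maximality. Each element of $B_0$ therefore generates a finite-dimensional associative algebra without nonzero idempotents, and so is nilpotent.

The projection onto $B_0$ is $\lim_{t\to\infty}\exp(-tL_e)$, so it maps $P$ into $P$. Thus $P\cap B_0$ spans $B_0$, and the pair $(B_0,P\cap B_0)$ satisfies our hypotheses. For $x$ in the relative interior of this cone, $L_x|_{B_0}$ is diagonalizable, and $L_x^nx=0$ for large $n$. Hence $x^2=0$. Squares therefore vanish on all of $B_0$, and (4.3) gives $B_0B=0$.

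If $\sum a_l^2=0$ in $J$, pointedness and (4.3) give $a_l=a_le=0$. So $J$ is formally real, and hence Euclidean [10, Chapter VIII].

For $m\in M$, write $m^2=a+\zeta\in J\oplus B_0$. The identity $[L_m,L_{m^2}]e=0$ reads $\frac12am=0$. Thus $m^3=0$ and $a^2=m^4=0$, so $a=0$. This proves (1).

The linearized Jordan identity gives $[L_e,L_{am}]=\frac12[L_a,L_m]$ for $a\in J$ and $m\in M$. Applying it to $a$ gives $a^2m=2a(am)$. Applying it to $m_1\in M$ gives $(am)m_1=m(am_1)$. This proves (2).

**Step 5: assertions (3) and (4).** The space $M\oplus B_0$ is an ideal with quotient $J$. If $x\in P^\circ$ has $J$-component $a$, Step 1 shows that $L_a|_J$ has nonnegative eigenvalues. So $a\in J_+$, and (3) follows by closure.

The projection is open, so in fact $a\in\operatorname{int}J_+$. The automorphism $\exp(-L_{\log a})$ of $P$ sends $x$ to some $e+m+\zeta$. Applying $\exp(-2L_m)$ then produces a point $x_0\in P^\circ\cap(e+B_0)$.

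Let $T$ be as in (4). Then $Tx_0=0$, so $\exp(tT)$ preserves $g_{x_0}$. Since $x_0^2=e$, equation (4.2) gives
$$\operatorname{Tr}L_{Tu}=g_{x_0}(e,Tu)=-g_{x_0}(Te,u)=0.$$
By (4.4) and Claim 1, $R_T=0$. This says that $T$ is a derivation. ∎

## 5. Proof of Theorem A

### 5.1. Orbits in the normal form

We use the following standard facts [10]. The cone $J_+$ is self-dual, and derivations of $J$ are skew. Each $J_+^k$ is an orbit of the identity component of $\operatorname{Aut}(J_+)$, whose Lie algebra consists of the maps $L_a+\delta$ with $\delta$ a derivation. The tangent space to $J_+^k$ at $w$ is $wJ=J(c,1)\oplus J(c,\frac12)$, where $c$ is the support idempotent of $w$.

Suppose $C$ has the form (2.1), and write $S=S(z)$. If $C(p)\succeq0$, then $S\succeq0$. Testing with $(te,m,0,0)$, for $m\in\ker S$, shows that $y\in\operatorname{ran}S$. For $h=0$, completing the square gives
$$C(p)(u,u)=4\langle w,a^2\rangle+\big|S^{1/2}(m+2\rho(a)S^+y)\big|^2.\tag{5.1}$$
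This proves (2.2).

The first three components of $\xi_u$ are
$$\dot x=4ax+2Q(y,m)+\delta_hx,\qquad\dot y=2\rho(a)y+Sm+K_hy,\qquad\dot z=0.$$
The definition of $Q$ gives
$$
\begin{aligned}
2aQ(y,m)&=Q(\rho(a)y,m)+Q(y,\rho(a)m),\\
\delta_hQ(y,m)&=Q(K_hy,m)+Q(y,K_hm),\\
Q(Sy,m)&=Q(y,Sm).
\end{aligned}
$$
Consequently, for fixed $z$ and $y\in\operatorname{ran}S$,
$$\dot w=4aw+\delta_hw,\qquad\dot y=2\rho(a)y+Sm+K_hy\in\operatorname{ran}S.\tag{5.2}$$

Let $\mathfrak l$ be the Lie algebra generated by the $\xi_u$. Their flows generate a connected Lie group $G$ of affine maps, with Lie algebra $\mathfrak l$.

**Lemma 5.1.** *Suppose $C(p)\succeq0$. If $C\succeq0$ on either the orbit $Gp$ or the leaf through $p$, then these two sets coincide.*

*Proof.* By (5.2), the projected flows preserve the connected manifold $O(z,k)$, and their generators span its tangent spaces. So $Gp$ projects onto $O(z,k)$. Since $C$ does not depend on $\lambda$, either hypothesis gives $C\succeq0$ on $O(z,k)\times H$.

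If $h\perp H(z,k)$, then $C(h,h)=0$ there, and hence $C(h,\cdot)=0$. Thus $\langle\lambda,h\rangle$ is constant on $Gp$. The orbit is therefore contained in the leaf.

For the converse, put $\Lambda=\{\xi(p):\xi\in\mathfrak l\}\cap H$. All fields in $\mathfrak l$ are invariant under translations by $H$. It follows that $\Lambda$ is the same at every point of the orbit. Also, if $\xi(q)\in H$, then $\exp(t\xi)q=q+t\xi(q)$. So $Gp+\Lambda=Gp$, and it remains to show that $H(z,k)\subset\Lambda$.

Let $h\in H$ be orthogonal to $\Lambda$. We have
$$\xi_e=(4x,2y,0,0),\qquad\xi_h=(\delta_hx,K_hy,0,Nh),\qquad[\xi_e,\xi_h]=(0,0,0,(\xi_eN)h).$$
On the orbit, the bracket takes values in $\Lambda$. Hence $n=\langle Nh,h\rangle$ is invariant there under the flow of $\xi_e$, which is $(x,y)\mapsto(t^2x,ty)$, $t>0$. Cauchy–Schwarz for $C$ along this flow gives
$$t^4\langle\delta_hx,a\rangle^2\le4t^2\langle x,a^2\rangle\,n,\qquad t^2\langle K_hy,m\rangle^2\le\langle Sm,m\rangle\,n.$$
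Letting $t\to\infty$ shows that $\delta_hx=0$ and $K_hy=0$ on the orbit. Thus $\xi_h$ itself takes values in $\Lambda$, and $n=0$. Since $N\succeq0$, we get $h\perp H(z,k)$. ∎

### 5.2. Every tangential pair has the normal form

**Proposition 5.2.** *The pair $(D,C)$ is tangential if and only if (A1) and (A2) hold in suitable affine coordinates.*

*Proof.* By Lemma 5.1, it suffices to put a tangential pair in the form (2.1).

Give $A$ the commutative product
$$(uv)(p):=\tfrac14\,C(p)(u',v').$$
From now on, products and squares of elements of $A$ refer to this product.

The cone $P$ is closed, and it is pointed because $D$ spans $V$. It contains all squares. So $B=P-P$ contains $AA$. Pullback by the flow of $\xi_{u'}$ is $\exp(4tL_u)$, which therefore preserves $P$.

Proposition 4.1 now gives $B=J\oplus M\oplus B_0$, and the constants lie in $B_0$. Cauchy–Schwarz on $D$ shows that $B_0A=0$.

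*We next find a complement $H$ of $B$ in $A$ with $eH=0$.* Given $h\in A$, write $eh=a+m+\zeta$. After replacing $h$ by $h-a-2m$, we have $eh=\zeta\in B_0$. Cauchy–Schwarz gives
$$|\zeta(p)|^2\le e(p)\cdot(h^2)(p)\qquad(p\in D).$$
Along the flow of $-\xi_{e'}$, the function $\zeta$ is constant, $e$ tends to zero, and $h^2\in B$ stays bounded. So $\zeta=0$. Doing this for a basis of $A/B$ gives $H$.

Fix an interior point $p_0$ of the convex hull of $D$. Nonzero elements of $P$ are positive at $p_0$. By (4.3), $m^2\ne0$ for $m\in M\setminus\{0\}$. So
$$\langle m,m_1\rangle=4(mm_1)(p_0)$$
is an inner product on $M$. Give $J$ its trace inner product. Choose a complement $Z$ of the constants in $B_0$, and any inner products on $Z$ and $H$.

Define affine coordinates on $V$ by
$$\langle x,a\rangle=a(p),\qquad\langle y,m\rangle=m(p),\qquad\langle z,\zeta\rangle=\zeta(p),\qquad\langle\lambda,h\rangle=h(p).$$
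Define $S$ and $N$ by $\langle S(z)m,m\rangle=4(m^2)(p)$ and $\langle N(x,y,z)h,h\rangle=4(h^2)(p)$. Then $S(z_0)=I$ for $z_0=z(p_0)$. By Proposition 4.1(2), each $\rho(a)$ is symmetric and commutes with each $S(z)$.

For $h\in H$, the map $T=L_h|_B$ belongs to $\mathfrak g$ and kills $e$ and $B_0$. By Proposition 4.1(4), it is a derivation. It commutes with $L_e$, so it preserves $J$ and $M$, and $[T,\rho(a)]=\rho(Ta)$ on $M$.

Moreover, $(Tm)m_1+m(Tm_1)=0$. Evaluating at $p_0$ shows that $T|_M$ is skew. Evaluating elsewhere then shows that it commutes with $S(z)$.

Put $\delta_h=-4T|_J$ and $K_h=-4T|_M$. Expanding $4(a+m+\zeta+h)^2$ gives (2.1). ∎

### 5.3. The critical drift

By Lemma 3.1 and Proposition 5.2, it remains to show that (A1) and (A2) imply
$$\theta(p,u)=2u(\gamma(p))\qquad\text{for every normal }u=(a,m,\zeta,h)\text{ at }p.$$

Let $\mathcal T$ be the tangent space at $p$ to the leaf. It contains $\operatorname{ran}C(p)$ and is annihilated by $u$. In particular, $\xi_u(p)=0$.

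For $v\in\ker C(p)$, the function $C(\cdot)(v,v)$ is nonnegative on the leaf and zero at $p$. Its derivative along $\mathcal T$ therefore vanishes. Polarizing gives $\xi_u'\mathcal T\subset\operatorname{ran}C(p)$. Hence
$$\theta(p,u)=\operatorname{Tr}(\xi_u'|_{\mathcal T}).$$

The trace of the linearization of a vector field at a zero does not depend on coordinates. We compute it from (5.2), in the coordinates $(w,y,\lambda)$ on the leaf. The field does not depend on $\lambda$, and compressions of the skew maps $\delta_h$ and $K_h$ are traceless. Two terms remain.

First, $u$ annihilates $wJ$, so $a\in J(c,0)$, where $c$ is the support idempotent of $w$. In each $J_i$, choose a Jordan frame diagonalizing both $w$ and $a$, with the support of $w$ listed first. On the Peirce space with indices $\alpha\le k_i<\beta$, which has dimension $d_i$, the map $4L_a$ is the scalar $2a_\beta$. It vanishes on $J(c,1)$. Its trace on $wJ$ is thus
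$$2\sum_id_ik_i\langle a,e_i\rangle.$$

Second, the form $\operatorname{Tr}(\rho(a)\rho(a_1)|_{\operatorname{ran}S})$ is associative. On each simple ideal it is therefore proportional to the trace form [10, Chapter III]. Evaluating at $e_i$ gives
$$\operatorname{Tr}(2\rho(a)|_{\operatorname{ran}S})=2\sum_i\frac{\operatorname{rank}(\rho(e_i)S)}{r_i}\langle a,e_i\rangle.$$
The sum of the two terms is $2u(\gamma(p))$. Theorem A is proved. ∎

## 6. Convex sets and the corollaries

### Proof of Theorem B

**The state space.** Suppose $S=S(z)\succeq0$. If $y\notin\operatorname{ran}S$, then $\langle e,W_\eta\rangle$ is unbounded below in $\eta$. If $y\in\operatorname{ran}S$, then
$$W_\eta=w+Q(S\eta_1,\eta_1),\qquad\eta_1=\eta-S^+y,\tag{6.1}$$
and the last term lies in $J_+$. So the set in (B1) equals
$$\{p:\ z\in F,\ y\in\operatorname{ran}S(z),\ w\in J_+\},\tag{6.2}$$
which is a union of leaves.

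Conversely, let $(D,C)$ be tangential with $D$ convex, and use the coordinates of Section 5.2. Functions in $P$ do not depend on $\lambda$, so $D+H=D$.

Put $F=\{z:(0,0,z,0)\in D\}$. This set is closed and convex. The flow of $-\xi_e$ shows that it is the projection of $D$ onto $Z$. By (2.2), $D$ is contained in (6.2).

At the interior point $p_0$, the element $w$ has full rank. The closure of its leaf contains a translate of $J_+$, so $J_+$ lies in the recession cone of $D$. Also $O(z,0)\times H\subset D$ for every $z\in F$. Adding $J_+$ shows that $D$ equals (6.2).

It remains to show that, given (A1) and (B1), condition (A3) is equivalent to (B2) and (B3).

**The jumps.** Let $q$ be an interior point and let $p\in D$. Then $q$ is a proper convex combination of $p$ and another point of $D$, so $\nu(p,\cdot)$ is dominated by a multiple of $\nu(q,\cdot)$. The jump measures at interior points thus have a common support $\Sigma$, which contains all the other supports. The support condition in (A3) implies $\operatorname{int}D+\Sigma\subset D$, and hence $D+\Sigma\subset D$. This is (B2). The converse is clear.

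**The normals.** By convexity, the normals at $p$ are the linear parts of the functions $u\in P$ vanishing at $p$. Write such a function as
$$u=\langle a,x\rangle+\langle m,y\rangle+\zeta(z),$$
with $\zeta$ affine. Nonnegativity on the slice $z=z_0$ forces $a\in J_+$ and $m=-2\rho(a)\eta$ for some $\eta$.

Then $u-\langle a,W_\eta\rangle$ depends only on $z$. It is nonnegative on $F$, because $W_\eta$ vanishes at the point $(Q(S(z)\eta,\eta),S(z)\eta,z,0)\in D$. By the spectral theorem for $a$, the function $u$ is a nonnegative combination of functions listed in (B3). Each one with a positive coefficient vanishes at $p$. So it suffices to test (A3) on these functions.

**The constants.** For a function of $z$ we have $u'(\gamma(p))=0$, as required.

Let $u=\langle c,W_\eta\rangle$, with $c\in J_i$ primitive, vanish at $p\in D$. By (6.1), $\langle c,w\rangle=0$. So $k_i\le r_i-1$ and $u'(\gamma(p))\le\gamma_i$. Thus (B3) implies the inequality in (A3).

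Conversely, assume (A3). The point $p_1=(e-c+Q(\eta,\eta),\eta,z_0,0)\in D$ is another zero of $u$. Put $p_t=(1-t)p+tp_1$. At $p_t$ we have $S\succeq tI$. Also $W_{\tilde\eta}(p_t)-t(e-c)\in J_+$ for every $\tilde\eta$, and so $w(p_t)-t(e-c)\in J_+$ by (6.1). Hence $u'(\gamma(p_t))=\gamma_i$ for $0<t\le1$.

By (A3), the function
$$t\mapsto u'(b(p_t))-\int u'(\chi(j))\,\nu(p_t,dj)$$
is finite and affine on $[0,1]$, and is at least $\gamma_i$ for $t>0$. Letting $t\to0$ gives (B3). ∎

### Proof of Corollary 1

For necessity we use only that $(D,C)$ is tangential. If $C(p)$ is positive definite, then $Z=0$, $S=I$ and $N(p)\succ0$. By (5.1), $w$ has full rank. So the leaf through $p$ is dense in (2.3), while (2.2) shows that $D$ is contained in (2.3). The two sets are equal.

Conversely, take $\delta=0$, $K=0$, $N=I$, $\nu=0$ and $b=\sum_i\gamma_ie_i$ in Theorem B. By (5.1), the covariance is positive definite in the interior.

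The decomposition $M=\bigoplus_i\rho(e_i)M$ splits (2.3) into factors. The list is then the classical classification of simple Euclidean Jordan algebras and their representations [10, 13]. Matrix algebras of rank other than two have only multiples of the standard representation. Rank-two algebras have Clifford modules. The exceptional algebra has no nonzero representation. There are finitely many possibilities in each dimension.

Since $\operatorname{tr}Q(y,y)=|y|^2$, the recession cone of (2.3) is $J_+\times\{0\}\times\mathbb R^n$. A closed convex cone is its own recession cone. So if $D$ is a cone, then $M=0$. If it is also proper, then $n=0$. ∎

### Proof of Corollary 2

By [1, Theorem 2.3], $C$ annihilates the normals of $D$. By Bony's theorem, the local flows of the $C^1$ fields $\xi_v=C(\cdot)(v,\cdot)$ preserve $D$.

Let $E=\operatorname{ran}C(p)$. Suppose $(p_n-p)/\varepsilon_n\to q_1$, with $p_n\in D$ and $\varepsilon_n\downarrow0$. Flowing from $p_n$ for time $\varepsilon_n$ shows that $q_1+\xi_v(p)\in T$. So $T+E=T$.

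The form $C_1(q_1)=\partial_{q_1}C(p)|_{\ker C(p)}$ is positive semidefinite for $q_1\in T$. It therefore vanishes for $q_1\in E$, and defines a linear covariance on $V/E$.

For $v\in\ker C(p)$, the flow of $\xi_v$ fixes $p$. Its linearization preserves $T$ and induces on $V/E$ the flow of $C_1(\cdot)(v,\cdot)$. So $(T/E,C_1)$ is tangential. These fields span $V/E$ at $q$, so $T/E$ has nonempty interior. The proof of Corollary 1 now applies to the cone $T/E$. ∎

## 7. Proof of Theorem C

**Existence.** Choose an affine basis of $V$ in $D$, and let $\bar\nu$ be the sum of the jump measures at its points. Then $\nu(p,\cdot)\le c(1+|p|)\bar\nu$, and $\int(|j|\wedge|j|^2)\,d\bar\nu<\infty$.

It follows that $\mathcal Gf\in C_0(D)$ for $f\in C_c^\infty$. By Lemma 3.1, $\mathcal G$ is a well-defined operator on the restrictions of such functions to $D$, and it satisfies the positive maximum principle. By [9, Theorem 4.5.4], there is a solution in the one-point compactification of $D$.

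The cutoffs $f_n=\vartheta(\cdot/n)$ satisfy $f_n\to1$ and $\mathcal Gf_n\to0$, boundedly and pointwise. For $|p|\le2n$, boundedness follows from Taylor's formula. For $|p|>2n$, use
$$|\mathcal Gf_n(p)|\le c(1+|p|)\,\bar\nu(|j|\ge|p|/2).$$
So the solution stays in $D$ [9, Theorem 4.3.8].

**Splitting the Riccati equation.** Assume now that $D$ is convex or $\nu=0$. Use the algebra $A=B\oplus H$ of Section 5.2, and put $\mathcal U=P^\circ+iA$. The Riccati field $\mathcal R(\psi)=-e^\psi\mathcal Ge^{-\psi}$ is the locally uniform limit on $\mathcal U$, as $\varepsilon\to0$, of
$$
\mathcal R_\varepsilon(\psi)=-2\psi^2+\psi'(b_\varepsilon)+\Gamma_\varepsilon(\psi),
$$
where
$$
b_\varepsilon=b-\int_{|j|>\varepsilon}\chi(j)\,\nu(\cdot,dj),\qquad
\Gamma_\varepsilon(\psi)=\int_{|j|>\varepsilon}(1-e^{-\psi'(j)})\,\nu(\cdot,dj).
$$
Each of the three terms is the derivative at $s=0$ of a family of self-maps of $\mathcal U$, indexed by $s\ge0$.

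*The jump term.* By (B2), $\operatorname{Re}\Gamma_\varepsilon(\psi)\in P$. So $\psi\mapsto\psi+s\Gamma_\varepsilon(\psi)$ preserves $\mathcal U$.

*The drift term.* If $D$ is convex, (B2) and (B3) give $u(b_\varepsilon(p))\ge0$ for every normal $u$. By Nagumo's theorem, the forward flow of $b_\varepsilon$ preserves $D$. If $\nu=0$, the flow of $b$ sends $p\in D$ to $\mathbb E_pX_s$. In both cases, pullback by the flow is an invertible linear map sending $P$ into $P$. It therefore preserves $B$, $P^\circ$ and $\mathcal U$.

*The quadratic term.* Let $\dot\psi=-2\psi^2$, with $\psi=f+ig$. Then $\dot f=-2L_ff+2g^2$. Since $L_f|_B\in\mathfrak g$ and $g^2\in P$, variation of constants keeps $f$ in $P^\circ$.

The $H$-component of $\psi$ is a constant $ih$. Its $J$-component $a=a_1+ia_2$ solves
$$\dot a=-2\big(a^2+2i\,ha-(h^2)_J\big).$$
By Proposition 4.1(3), $a_1\in J_+$. Therefore
$$\tfrac{d}{ds}|a|^2\le-4\langle a_1,a_1^2+a_2^2\rangle+c(1+|a|^2)\le c(1+|a|^2).$$
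Given $a$, the $M$-component solves a linear equation, and the $B_0$-component follows by integration. So this flow is global.

**Global solvability.** Write $\psi_t=\beta_t+ih_t$, with $\beta_t\in\Omega:=P^\circ+iB$ and $h_t\in H$. The quadratic and jump terms take values in $B_{\mathbb C}$, as does $\psi'(b-b_\varepsilon)$. The drift term preserves $B$. Hence $h_t$ solves an autonomous linear equation that does not depend on $\varepsilon$.

We use the standard invariant-metric argument for holomorphic semigroups. Let $\kappa$ be the Carathéodory distance on $\Omega$. It is locally Lipschitz and does not increase under holomorphic self-maps. Fix $\beta_*\in P^\circ$. Balls for $\kappa$ about $\beta_*$ are relatively compact in $\Omega$, as one sees by testing against the functionals $\ell\in P^*$ with $\ell(\beta_*)=1$.

Fix $t$. Compose the three self-maps above, apply the result to $\beta+ih_t$, and project onto $B_{\mathbb C}$. This gives holomorphic maps $\Psi_s:\Omega\to\Omega$ with
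$$\Psi_s(\beta)=\beta+s\,\mathcal R_\varepsilon(\beta+ih_t)_B+o(s).$$
A local solution of the $\varepsilon$-equation satisfies $\beta_{t+s}=\Psi_s(\beta_t)+o(s)$. Consequently,
$$
\kappa(\beta_{t+s},\beta_*)\le\kappa(\beta_t,\beta_*)+cs\,|\mathcal R_\varepsilon(\beta_*+ih_t)|+o(s).
$$
On bounded time intervals, the solutions therefore stay in a compact subset of $\Omega$ that does not depend on $\varepsilon$. They are global, and Arzelà–Ascoli gives a global solution of $\dot\psi=\mathcal R(\psi)$ in $\mathcal U$.

**Transform formula and uniqueness.** Any solution $X$ of the martingale problem is a semimartingale with differential characteristics $(b,C,\nu)(X_-)$ [14, Theorem II.2.42]. By Itô's formula, $e^{-\psi_{t-s}(X_s)}$, $0\le s\le t$, is a local martingale. Its modulus is at most one, so
$$\mathbb E\,e^{-\psi_0(X_t)}=\mathbb E\,e^{-\psi_t(X_0)}.$$
Fix $\operatorname{Re}\psi_0=f\in P^\circ$ and vary the imaginary part. The formula determines the Fourier transform of $e^{-f}\operatorname{Law}(X_t)$, and hence the law of $X_t$, for every initial law. Uniqueness and the Markov property follow from [9, Theorem 4.4.2]. ∎

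## References

1. E. Abi Jaber, B. Bouchard, C. Illand, Stochastic invariance of closed sets with non-Lipschitz coefficients, *Stochastic Process. Appl.* 129 (2019).
2. E. Abi Jaber, Stochastic invariance of closed sets for jump-diffusions with non-Lipschitz coefficients, *Electron. Commun. Probab.* 22 (2017).
3. E. Abi Jaber, S. Tappe, Stochastic invariance in infinite dimension beyond Lipschitz coefficients, arXiv:2602.18902.
4. J.-M. Bony, Principe du maximum, inégalité de Harnack et unicité du problème de Cauchy pour les opérateurs elliptiques dégénérés, *Ann. Inst. Fourier* 19 (1969).
5. C. Cuchiero, D. Filipović, E. Mayerhofer, J. Teichmann, Affine processes on positive semidefinite matrices, *Ann. Appl. Probab.* 21 (2011).
6. C. Cuchiero, M. Keller-Ressel, E. Mayerhofer, J. Teichmann, Affine processes on symmetric cones, *J. Theoret. Probab.* 29 (2016).
7. C. Cuchiero, J. Teichmann, Path properties and regularity of affine processes on general state spaces, *Séminaire de Probabilités XLV* (2013).
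8. D. Duffie, D. Filipović, W. Schachermayer, Affine processes and applications in finance, *Ann. Appl. Probab.* 13 (2003).
9. S. Ethier, T. Kurtz, *Markov Processes: Characterization and Convergence*, Wiley, 1986.
10. J. Faraut, A. Korányi, *Analysis on Symmetric Cones*, Oxford, 1994.
11. C. Gourieroux, R. Sufana, A classification of two-factor affine diffusion term structure models, *J. Financial Econometrics* 4 (2006).
12. P. Graczyk, J. Małecki, E. Mayerhofer, A characterization of Wishart processes and Wishart distributions, *Stochastic Process. Appl.* 128 (2018).
13. N. Jacobson, *Structure and Representations of Jordan Algebras*, AMS, 1968.
14. J. Jacod, A. Shiryaev, *Limit Theorems for Stochastic Processes*, 2nd ed., Springer, 2003.
15. W. Kaup, Y. Matsushima, T. Ochiai, On the automorphisms and equivalences of generalized Siegel domains, *Amer. J. Math.* 92 (1970).
16. M. Keller-Ressel, W. Schachermayer, J. Teichmann, Regularity of affine processes on general state spaces, *Electron. J. Probab.* 18 (2013).
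17. E. Mayerhofer, Wishart processes and Wishart distributions: an affine processes point of view, arXiv:1201.6634.
18. E. B. Vinberg, The theory of convex homogeneous cones, *Trans. Moscow Math. Soc.* 12 (1963).
19. O. S. Rothaus, Siegel domains and representations of Jordan algebras, *Trans. Amer. Math. Soc.* 271 (1982).
20. P. Spreij, E. Veerman, Affine diffusions with non-canonical state space, *Stoch. Anal. Appl.* 30 (2012).
21. P. Spreij, E. Veerman, The affine transform formula for affine jump-diffusions with a general closed convex state space, arXiv:1005.1099.
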